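\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{Positive scalar curvature and almost mean convex boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge3$, let $\eta_n$ be the positive solution of
$\int_0^{\pi/2}(1+\eta^2\sec^2\sigma)^{-\frac{n-1}{n}}d\sigma=\frac\pi3$.
We consider metrics on compact $n$-manifolds with scalar curvature $R\ge n(n-1)$ and normalized boundary mean curvature $H\ge-\eta_n$. We prove that no such metric exists on the $n$-torus minus a ball for $3\le n\le7$, or on a hyperbolic $3$-manifold with totally geodesic boundary. This answers a question of Gromov in these dimensions. For $n\le7$ there is also none on $F\times T^{n-2}$ when $F$ is a surface with boundary and $\chi(F)<0$, and for these manifolds $\eta_n$ is the best possible constant. In dimension three we classify the orientable manifolds that carry such a metric. They are built from spherical space forms, $S^2\times S^1$, balls and $I$-bundles, and each of them carries metrics with $R\ge6$ and $H\ge-\eta$ for every $\eta>0$. As a consequence, every closed connected embedded surface in $S^3$ with $|H|\le\eta_3\approx0.466$ is unknotted, whatever its genus and area.
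\end{abstract}

\maketitle

\section{Introduction}

Manifolds with positive scalar curvature and mean convex boundary were studied by Gromov and Lawson in \cite{GL1}, who showed that their doubles have positive scalar curvature. From this, Carlotto and Li \cite{CL} proved that the compact orientable examples of dimension three are the connected sums of handlebodies, spherical space forms and copies of $S^2\times S^1$. Obstructions in higher dimensions can be found in \cite{BC} and \cite{BH}.

Doubling is no longer available when the mean curvature is allowed to be slightly negative. In \cite{G2}, Gromov asked when a given manifold carries a metric with prescribed lower bounds on the scalar curvature and on the mean curvature of the boundary; see also \cite[Question 8(a)]{SW}. In particular, he left open whether every positive bound on the first is compatible with every negative bound on the second, for the $n$-torus minus a ball and for compact hyperbolic manifolds with totally geodesic boundary. After scaling, the problem is to decide which manifolds carry metrics with $R\ge n(n-1)$ and $H\ge-\eta$ for every $\eta>0$. Thin $I$-bundles do, so the answer differs from the one for $\eta=0$.

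In this paper we solve this problem for all orientable $3$-manifolds, and we find an obstruction for $n\le7$. The obstruction holds up to the number $\eta_n$ defined by
\begin{equation}\label{eta}
\int_0^{\pi/2}\Big(1+\frac{\eta_n^2}{\cos^2\sigma}\Big)^{-\frac{n-1}{n}}d\sigma=\frac\pi3 .
\end{equation}
It rules out the punctured torus for $3\le n\le 7$, and all hyperbolic manifolds with totally geodesic boundary for $n=3$ (Corollary \ref{examples}). For hyperbolic manifolds with $4\le n\le7$ we need a hypothesis on the cohomology, and we make no claim about them otherwise. The restriction $n\le7$ comes from the regularity of area minimizers. The constant $\eta_n$ cannot be improved (Theorem \ref{sharp}). In dimension three there is a gap: a manifold that admits $H\ge-\eta_3$ admits $H\ge-\eta$ for every $\eta>0$ (Theorem \ref{class}).

The reduction to surfaces by free boundary minimal hypersurfaces is well known. In \cite{Am}, \cite{CFP} and \cite{BC} it is followed by the Gauss--Bonnet theorem. With $H\ge-\eta$ this leaves an error of $\eta$ times the length of the boundary, which is not under control. The estimates of Bray and Stern \cite{BS} for the Thurston norm also contain an integral over the boundary. The main work here is Theorem \ref{surface}, which avoids this error. We map the universal cover of the surface conformally into a fixed triangle with three cusps, and we take the test function from that triangle. The equation \eqref{eta} is the condition for the triangle to close up.

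Several ingredients have precedents. Powers of a conformal factor were used as test functions by Fischer-Colbrie and Schoen \cite{FS}. The function $\cos^{2/n}(nr/2)$ in our model is the one in Gromov's band inequality \cite{G1}. Brendle and Hung \cite{BrH} combined free boundary slicing with a different sharp two-dimensional inequality. Closing a profile curve by studying its angle integral between its two limiting values is the method used for rotational hypersurfaces by Otsuki \cite{O} and Perdomo \cite{P}.

Lawson \cite{L} proved that closed embedded minimal surfaces in $S^3$ are unknotted, and Meeks, Simon and Yau \cite{MSY} extended this to metrics of positive scalar curvature. Embedded tori of constant mean curvature in $S^3$ are rotational by the theorem of Andrews and Li \cite{AL}, so they are unknotted too. As a consequence of our classification, Lawson's conclusion holds in every genus for all connected surfaces with $|H|\le\eta_3$ (Theorem \ref{unknot}).

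\section{Preliminaries}

Let $X$ be a compact Riemannian manifold of dimension $n\ge3$. We write $R$ for its scalar curvature and $\nu$ for the outward unit normal of $\partial X$. We write $H$ for the average of the principal curvatures of $\partial X$, so that $H=1$ for the Euclidean unit ball. For $\eta\ge0$, we call the metric an \emph{$\eta$-metric} if
$$R\ge n(n-1)\qquad\text{and}\qquad H\ge-\eta .$$
On a surface, $K$ is the Gauss curvature and $k$ is the geodesic curvature of the boundary. Throughout the paper,
$$q=\frac{n(n-1)}2,\qquad \gamma=\frac{2(n-2)}{n-1}.$$

Let $(S,g)$ be a surface, let $u_1,\dots,u_{n-2}$ be positive functions on it, and put $b=\sum\log u_i$. The metric $g+\sum u_i^2d\theta_i^2$ on $S\times T^{n-2}$ has
\begin{equation}\label{warp}
R=2K-2\Delta b-|\nabla b|^2-\sum|\nabla\log u_i|^2,\qquad (n-1)H=k+\partial_\nu b .
\end{equation}

We will use the following regularity theorem (\cite{F} in the interior, \cite{Gr} at the boundary). In a compact oriented manifold $Y$ of dimension $m\le7$, every nonzero class in $H_{m-1}(Y,\partial Y;\mathbb Z)$ has an area minimizing representative. It is an integer combination of smooth, oriented, properly embedded hypersurfaces that meet $\partial Y$ orthogonally. Area lying on $\partial Y$ is not counted, and no convexity of $\partial Y$ is required.

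The next theorem is the usual descent of \cite{SY}, \cite{FS} and \cite{GL3}. We include the proof in order to keep track of the boundary term.

\begin{thm}\label{descent}
Let $X$ be a compact oriented manifold of dimension $3\le n\le7$ with an $\eta$-metric, and let $\alpha_1,\dots,\alpha_{n-2}\in H^1(X;\mathbb Z)$. The class in $H_2(X,\partial X)$ dual to $\alpha_1\cup\dots\cup\alpha_{n-2}$ is an integer combination of compact, connected, oriented, properly embedded surfaces $S$ with the following property. On the universal cover $\tilde S$, every compactly supported Lipschitz function $\varphi$ satisfies
\begin{equation}\label{stab}
q\int_{\tilde S}\varphi^2\le\int_{\tilde S}\big(\gamma|\nabla\varphi|^2+K\varphi^2\big)+\int_{\partial\tilde S}\big(k+(n-1)\eta\big)\varphi^2 .
\end{equation}
\end{thm}

\begin{proof}
We claim that for $0\le j\le n-2$, the dual of $\alpha_1\cup\dots\cup\alpha_j$ is an integer combination of connected, oriented, properly embedded submanifolds $Y$ of codimension $j$, each carrying positive functions $u_1,\dots,u_j$ such that $g_Y+\sum u_i^2d\theta_i^2$ is an $\eta$-metric on $Y\times T^j$. This is clear for $j=0$.

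Suppose it holds for some $j<n-2$. In the class dual to $\alpha_{j+1}|_Y$, if it is nonzero, minimize the area with weight $u_1\cdots u_j$. This is the area for a conformal metric, so the regularity theorem applies. Let $Y'$ be a component of the minimizer. Then $Y'\times T^j$ is a free boundary minimal hypersurface of $Y\times T^j$. Let $\mathbf n$ be its unit normal and $A$ its second fundamental form, and let $II$ be the second fundamental form of $\partial Y\times T^j$.

The first eigenfunction $u_{j+1}>0$ of the stability form of $Y'\times T^j$ is unique up to scale, hence invariant under $T^j$. Since $Y'$ is minimizing, its eigenvalue is nonnegative:
$$\Delta u_{j+1}+\big(\mathrm{Ric}(\mathbf n,\mathbf n)+|A|^2\big)u_{j+1}\le0,\qquad \partial_\nu u_{j+1}=II(\mathbf n,\mathbf n)\,u_{j+1}.$$
Adding the term $u_{j+1}^2d\theta_{j+1}^2$ changes the scalar curvature of $Y'\times T^j$ by $-2\Delta u_{j+1}/u_{j+1}$. By the Gauss equation, the result is at least $R+|A|^2$. The trace of the second fundamental form of the boundary changes by $II(\mathbf n,\mathbf n)$, so it becomes the trace of $II$. This proves the claim for $j+1$.

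For $j=n-2$ we obtain surfaces $S$. By \eqref{warp} and the inequality $\sum|\nabla\log u_i|^2\ge|\nabla b|^2/(n-2)$,
$$K-\Delta b-\gamma^{-1}|\nabla b|^2\ge q,\qquad k+\partial_\nu b\ge-(n-1)\eta .$$
Lift these inequalities to $\tilde S$, multiply the first by $\varphi^2$ and integrate by parts. Since $2\varphi\langle\nabla\varphi,\nabla b\rangle-\gamma^{-1}\varphi^2|\nabla b|^2\le\gamma|\nabla\varphi|^2$, we obtain \eqref{stab}.
\end{proof}

\section{Construction of the model triangle}

In this section we build the surface that will be compared with $\tilde S$. All quantities refer to the metric $g_0$ defined next.

\subsection{The function $v$ and its equations}

Let $P$ be the disc $0\le r<\pi/n$, with polar angle $\tau$. Put
$$x=\frac{nr}2,\qquad u=\cos^{2/n}x,\qquad f=\frac2n\,u\tan x,\qquad v=u^{n-1},\qquad g_0=dr^2+f^2d\tau^2 .$$
Since $f$ is odd and $f'(0)=1$, the metric is real analytic on $P$. We have $u'=-u\tan x=-\frac n2f$, and therefore $\Delta u=2u''$ and $K_0=-u'''/u'$. Using $u''/u=-\frac n2-\frac{n-2}2\tan^2x$, we get
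\begin{equation}\label{model}
\Delta v=-2qv,\qquad K_0=-\frac{n(n-3)}2-\frac{(n-1)(n-2)}2\tan^2x\le0,\qquad |v'|f=\frac{2(n-1)}n\sin^2x\le2 .
\end{equation}
Since $|\nabla v|=(n-1)v\tan x$, it follows that
\begin{equation}\label{key}
\frac{\gamma|\nabla v|^2}{4v}+K_0v+\frac{\Delta v}{n-1}=-qv .
\end{equation}
The same formulas and \eqref{warp} show that $g_0+u^2\sum_{i=1}^{n-2} d\theta_i^2$ has $R=n(n-1)$. The area of $P$ is $4\pi/n$.

\subsection{The sides and their angle}

Consider a curve in $P$ that is a graph over $r$. Write its unit tangent and unit normal as
$$\sin\sigma\,\partial_r+\frac{\cos\sigma}{f}\,\partial_\tau\qquad\text{and}\qquad\nu=\cos\sigma\,\partial_r-\frac{\sin\sigma}f\,\partial_\tau .$$
Extend $\nu$ independently of $\tau$. Since $k=\operatorname{div}\nu$ and $u^{n-2}f=\frac2nv\tan x$, we have
\begin{equation}\label{curve}
k+(n-2)\frac{\partial_\nu u}u=\frac{(v\tan x\cos\sigma)'}{v\tan x}.
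\end{equation}

For $a>0$, let $\beta_a$ be the curve
$$\tan x=\frac a{\cos\sigma},\qquad \tau=\int_0^\sigma\Big(1+\frac{a^2}{\cos^2s}\Big)^{-\frac{n-1}n}ds,\qquad -\frac\pi2<\sigma<\frac\pi2 .$$
Here $d\tau/d\sigma=v$. Thus $f\,d\tau/d\sigma=\frac2n\sin x\cos x$ and $dr/d\sigma=\frac2n\sin x\cos x\tan\sigma$, so the parameter $\sigma$ is the angle introduced above. On $\beta_a$ we have $\partial_\nu u/u=-a$, and \eqref{curve} gives
\begin{equation}\label{side}
k=-a,\qquad \partial_\nu v=-(n-1)av .
\end{equation}
Both ends of $\beta_a$ tend to $r=\pi/n$, at the angles $\tau=\pm\Theta(a)$, where
$$\Theta(a)=\int_0^{\pi/2}\Big(1+\frac{a^2}{\cos^2\sigma}\Big)^{-\frac{n-1}n}d\sigma .$$

\begin{lem}\label{angle}
There is exactly one $\eta_n>0$ with $\Theta(\eta_n)=\pi/3$. It satisfies $1/\sqrt8<\eta_n<1/\sqrt3$. Moreover, $\eta_3>2/\sqrt{21}>0.43$.
\end{lem}

\begin{proof}
The function $\Theta$ is continuous and strictly decreasing. It tends to $\pi/2$ as $a\to0$ and to $0$ as $a\to\infty$. This gives existence and uniqueness.

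Put $y=\cos^2\sigma/(\cos^2\sigma+a^2)$ and $s=a/\sqrt{1+a^2}$, and let brackets denote averages over $(0,\pi/2)$. Then $a=\eta_n$ exactly when $\langle y^{(n-1)/n}\rangle=2/3$. Elementary integration gives
$$\langle y^{1/2}\rangle=\tfrac2\pi\operatorname{arccot}a,\qquad\langle y\rangle=1-s,\qquad\langle y^2\rangle=(1-s)^2(1+s/2).$$
The first two bounds follow from $y<y^{(n-1)/n}<y^{1/2}$. By H\"older's inequality, $\langle y^{2/3}\rangle^3\ge\langle y\rangle^4/\langle y^2\rangle$. For $a=2/\sqrt{21}$ we have $s=2/5$, and the right side equals $3/10>(2/3)^3$.
\end{proof}

Numerically $\eta_3\approx0.466$. We will not use this value.

\subsection{The triangle as a conformal disc}

The curve $\beta_{\eta_n}$ and its rotations by $\pm2\pi/3$ bound a region that contains the origin. Let $D$ be this region together with its three sides. By \eqref{side},
\begin{equation}\label{bdry}
k_0=-\eta_n,\qquad\partial_\nu v=-(n-1)\eta_nv\qquad\text{on }\partial D .
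\end{equation}
Let $\omega(\delta)$ be the total angle subtended by $D\cap\{v=\delta\}$. Since $\Theta(\eta_n)=\pi/3$, the function $\omega(\delta)$ decreases to $0$ as $\delta\to0$. By \eqref{model}, the flux of $\nabla v$ through this set is at most $2\omega(\delta)$. The divergence theorem then gives
\begin{equation}\label{balance}
(n-1)\eta_n\int_{\partial D}v=2q\int_Dv .
\end{equation}

Let $B$ be the open unit disc in $\mathbb C$.

\begin{lem}\label{triangle}
For any set $E$ of three points of $\partial B$, there is a conformal diffeomorphism of $\bar B\setminus E$ onto $D$. If we write $g_0=\rho_0^2|dz|^2$, then $\rho_0(z)\le C/\dist(z,E)$ for a constant $C$.
\end{lem}

\begin{proof}
The function $1/f$ is integrable near $r=\pi/n$, so $P$ is conformally a Euclidean disc. In this disc the sides of $D$ are three analytic arcs, and with their three endpoints they form a Jordan curve. The theorems of Riemann and Carath\'eodory and the reflection principle give the diffeomorphism. A M\"obius transformation sends the three endpoints to $E$.

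Since $K_0\le0$, the function $\log\rho_0$ is subharmonic in $B$. On $\partial B\setminus E$ its outward derivative is $k_0\rho_0-1<0$. Hence its extension by $\rho_0(z)=\rho_0(1/\bar z)$ is subharmonic in $\mathbb C\setminus E$, and so is $\rho_0^2$. Apply the mean value inequality on the disc of radius $\frac14\dist(z,E)$ about $z\in\bar B\setminus E$. This disc lies in $\{|z|\le3/2\}$, where $\rho_0^2$ is integrable because $D$ has finite area. The bound follows.
\end{proof}

\section{Surfaces with almost convex boundary}

Let $(S,g)$ be a compact, connected, oriented surface with $\partial S\ne\emptyset$ and $\chi(S)<0$. By uniformization, $S$ is conformally $(\bar B\setminus\Lambda)/\Gamma$. Here $\Gamma$ is a nonelementary Fuchsian group, and its limit set $\Lambda$ is an infinite proper subset of $\partial B$. The group acts freely and properly discontinuously on the complement of $\Lambda$ in the Riemann sphere. We identify $\tilde S$ with $\bar B\setminus\Lambda$ and write $g=\rho^2|dz|^2$.

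\begin{lem}\label{cover}
We have $\rho(z)\ge c/\dist(z,\Lambda)$ for some $c>0$, and $\rho$ is integrable on $B$ with respect to Euclidean area.
\end{lem}

\begin{proof}
Choose a compact set $Z\subset\tilde S$ whose translates cover $\tilde S$. We may assume that $Z$ contains an arc $I\subset\partial B$ whose translates are pairwise disjoint. For $\Phi\in\Gamma$, let $\ell_\Phi$ be the Euclidean length of $\Phi(I)$. Then $\sum\ell_\Phi\le2\pi$.

The poles $\Phi^{-1}(\infty)$ lie outside $\bar B$ and accumulate only on $\Lambda$. Hence there is $\epsilon>0$ such that the $\epsilon$-neighborhood of $Z$ contains no pole and no point of $\Lambda$. For $\Phi\neq\mathrm{id}$, the function $|\Phi'(z)|$ is a constant multiple of $|z-\Phi^{-1}(\infty)|^{-2}$. So $|\Phi'|$ is comparable to $\ell_\Phi$ on $Z$, with constants independent of $\Phi$.

Since $\rho(\Phi z)|\Phi'(z)|=\rho(z)$, the function $\rho$ is comparable to $1/\ell_\Phi$ on $\Phi(Z)$. This set has Euclidean area at most $C\ell_\Phi^2$. Therefore $\int_B\rho\le C\sum\ell_\Phi<\infty$.

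Finally, for $z\in Z$, the image under $\Phi$ of the $\epsilon$-disc about $z$ misses $\Lambda$. Koebe's theorem gives $\dist(\Phi z,\Lambda)\ge\epsilon|\Phi'(z)|/4$, which proves the lower bound.
\end{proof}

We can now prove the result on which the rest of the paper depends.

\begin{thm}\label{surface}
Let $n\ge3$ and $\eta\ge0$. Let $S$ be a compact, connected, oriented surface with $\partial S\neq\emptyset$ and $\chi(S)<0$. If \eqref{stab} holds on $\tilde S$, then $\eta>\eta_n$.
\end{thm}

\begin{proof}
Choose three points $E\subset\Lambda$, and use Lemma \ref{triangle} to regard $\tilde S=\bar B\setminus\Lambda$ as a subset of $D$. It contains the interior of $D$, and $\partial\tilde S\subset\partial D$. Put $w=(\rho_0/\rho)^{1/2}$, so that $g=w^{-4}g_0$. Lemmas \ref{triangle} and \ref{cover} give two facts:
\begin{equation}\label{facts}
\sup w<\infty,\qquad\int_{D\cap\{v\ge\delta\}}w^{-2}\,dA_0<\infty\quad\text{for every }\delta>0 .
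\end{equation}
The first holds because $\dist(z,\Lambda)\le\dist(z,E)$. The second holds because $w^{-2}dA_0$ is $\rho\rho_0$ times Euclidean area, and $\rho_0$ is bounded on the compact set $D\cap\{v\ge\delta\}$.

From now on, gradients and integrals refer to $g_0$. The conformal change formulas are
$$K\,dA=(K_0+2\Delta\log w)\,dA_0,\qquad k\,ds=(k_0-2\partial_\nu\log w)\,ds_0 .$$
Take $\varphi=\psi w$ in \eqref{stab} and integrate the term $\Delta\log w$ by parts. With $k_0=-\eta_n$, we get
\begin{multline}\label{first}
q\int\frac{\psi^2}{w^2}\le\int\Big(\gamma w^2|\nabla\psi|^2+(2\gamma-4)\psi w\langle\nabla\psi,\nabla w\rangle-(4-\gamma)\psi^2|\nabla w|^2+K_0\psi^2w^2\Big)\\
+\int_{\partial\tilde S}\big((n-1)\eta-\eta_nw^2\big)\psi^2 .
\end{multline}

Now let $\psi=\zeta\sqrt v$, where $0\le\zeta\le1$ is Lipschitz with compact support in $\tilde S$. Since $2-\gamma=\frac2{n-1}$,
$$(2\gamma-4)\psi w\langle\nabla\psi,\nabla w\rangle=-\frac{\zeta^2}{n-1}\langle\nabla v,\nabla w^2\rangle+(2\gamma-4)v\zeta w\langle\nabla\zeta,\nabla w\rangle .$$
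By \eqref{bdry}, the first term on the right integrates to
$$\frac1{n-1}\int w^2\big(\zeta^2\Delta v+2\zeta\langle\nabla\zeta,\nabla v\rangle\big)+\eta_n\int_{\partial\tilde S}\zeta^2vw^2 .$$
This boundary integral cancels the last term of \eqref{first}. For the second term we use
$$(2\gamma-4)\zeta w\langle\nabla\zeta,\nabla w\rangle-(4-\gamma)\zeta^2|\nabla w|^2\le\frac{(2-\gamma)^2}{4-\gamma}\,w^2|\nabla\zeta|^2 .$$
We also have
$$|\nabla\psi|^2=\zeta^2\frac{|\nabla v|^2}{4v}+\zeta\langle\nabla\zeta,\nabla v\rangle+v|\nabla\zeta|^2 .$$
Let us collect the terms. By \eqref{key}, the coefficient of $\zeta^2w^2$ is $-qv$. The coefficient of $w^2\zeta\langle\nabla\zeta,\nabla v\rangle$ is $\gamma+\frac2{n-1}=2$. The coefficient of $w^2v|\nabla\zeta|^2$ is $\gamma+\frac{(2-\gamma)^2}{4-\gamma}=\frac4{4-\gamma}\le2$. Therefore
\begin{equation}\label{second}
q\int\zeta^2v\,(w^2+w^{-2})\le(n-1)\eta\int_{\partial D}v+2\int w^2\big(v|\nabla\zeta|^2+|\nabla\zeta||\nabla v|\big).
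\end{equation}

It remains to remove the cutoff. Let $d$ be the $g$-distance from a point of $\tilde S$, and take $\zeta=\zeta_\delta\,\xi_L$, where
$$\zeta_\delta=\min\{1,(v/\delta-1)_+\},\qquad\xi_L=\min\{1,(L+1-d)_+\}.$$
The support is compact because $\tilde S$ is complete. We have $|\nabla\xi_L|\le w^{-2}$. So the terms that contain $\nabla\xi_L$ contribute at most
$$C_\delta\int_{\{v\ge\delta,\ d\ge L\}}(w^{-2}+1)$$
to the last integral in \eqref{second}. By \eqref{facts}, this tends to $0$ as $L\to\infty$. Since $w$ is bounded, the terms that contain $\nabla\zeta_\delta$ contribute at most
$$\frac C\delta\int_{D\cap\{\delta\le v\le2\delta\}}|\nabla v|^2=\frac C\delta\int_\delta^{2\delta}|v'|f\,\omega(v)\,dv\le2C\,\omega(2\delta),$$
where $C$ does not depend on $\delta$ or $L$. Let $L\to\infty$ and then $\delta\to0$. Using \eqref{balance}, we obtain
$$\int_Dv\,(w^2+w^{-2})\le\frac{2\eta}{\eta_n}\int_Dv .$$
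If $\eta\le\eta_n$, this forces $w\equiv1$, that is, $g=g_0$. This is impossible, because $\tilde S$ has infinite area and $D$ has finite area.
\end{proof}

\section{Manifolds with almost mean convex boundary, general case}

\begin{thm}\label{general}
Let $X$ be a compact oriented manifold of dimension $3\le n\le7$ with an $\eta_n$-metric. For any $\alpha_1,\dots,\alpha_{n-2}\in H^1(X;\mathbb Z)$, the class in $H_2(X,\partial X)$ dual to $\alpha_1\cup\dots\cup\alpha_{n-2}$ is an integer combination of properly embedded spheres, discs and annuli.
\end{thm}

\begin{proof}
Let $S$ be one of the surfaces given by Theorem \ref{descent}. If $\partial S\ne\emptyset$, then $\chi(S)\ge0$ by Theorem \ref{surface}, so $S$ is a disc or an annulus. If $S$ is closed, integrate over $S$ the inequality $K-\Delta b\ge q$ from the proof of Theorem \ref{descent}. This gives $\chi(S)>0$, so $S$ is a sphere.
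\end{proof}

\begin{cor}\label{examples}
For $3\le n\le7$, none of the following manifolds carries an $\eta_n$-metric.
\begin{enumerate}
\item The torus $T^n$ minus an open ball.
\item $F\times T^{n-2}$, where $F$ is a compact connected oriented surface with boundary and $\chi(F)<0$.
\item A compact hyperbolic $3$-manifold with nonempty totally geodesic boundary.
\item A compact hyperbolic $n$-manifold with totally geodesic boundary, provided that some oriented finite cover has $n-2$ classes of degree one with nonzero cup product.
\end{enumerate}
\end{cor}

\begin{proof}
In each case we contradict Theorem \ref{general}. Below, $S$ is a sphere, a disc or an annulus.

(1) Let $\alpha_1,\dots,\alpha_n$ be the standard basis of $H^1(T^n)$. The classes $\alpha_{n-1}$ and $\alpha_n$ lift to $H^1(X,\partial X)$, and their product takes the value $\pm1$ on the dual of $\alpha_1\cup\dots\cup\alpha_{n-2}$. But $H^1(S,\partial S)$ has rank at most one, so this product vanishes on $S$.

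(2) The product of the standard classes of $T^{n-2}$ is dual to $\pm[F]$. Any map $(S,\partial S)\to(F,\partial F)$ has degree zero. Indeed, a map of nonzero degree sends $\pi_1S$ onto a subgroup of finite index, whereas $\pi_1S$ is cyclic and $\pi_1F$ is a nonabelian free group.

(4) The metric lifts to finite covers, so we may assume that $X$ itself has the nonzero product. Its universal cover is a convex subset of hyperbolic space bounded by hyperplanes. No nontrivial deck transformation preserves two of these hyperplanes, because its axis would lie in both. Hence an annulus whose core is nontrivial in $\pi_1X$ lifts to a strip with both edges in one hyperplane. The nearest point projection then deforms it into $\partial X$. In the remaining cases, the boundary curves of $S$ can be capped in $\partial X$, and $\pi_2X=0$. So $[S]=0$ in $H_2(X,\partial X)$ in all cases.

(3) The boundary of the orientation cover has positive genus, so this cover has $H^1\ne0$. Thus (4) applies.
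\end{proof}

\section{A classification in dimension three}

We will use the following results; \cite{AFW} is a general reference. Let $N$ be a compact, orientable, irreducible $3$-manifold whose boundary is empty or incompressible. If $\pi_1N$ is infinite, then $N$ is aspherical and $\pi_1N$ is torsion free.

\begin{enumerate}
\item[(a)] If $N$ is closed and $\pi_1N$ is finite, then $N$ is a spherical space form (Perelman). If $N$ is closed and $\pi_1N$ is infinite, then some finite cover of $N$ has positive first Betti number (geometrization and \cite{Ag2}).

\item[(b)] If $\partial N\ne\emptyset$, then $\pi_1N$ is virtually RFRS (\cite{Ag1}, \cite{Ag2}, \cite{Wi}, \cite{PW}; see \cite[Section 1]{FK}). Thus there are finite index subgroups $G_0\supset G_1\supset\cdots$ with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\mathbb Q)$.

\item[(c)] If $\partial N\ne\emptyset$, then $N$ contains a compact characteristic submanifold $V$, possibly empty (\cite{JS}, \cite{J}). Its frontier consists of incompressible annuli and tori. If $V=N$, then $N$ is Seifert fibered or an $I$-bundle over a closed surface. Every $\pi_1$-injective map of an annulus $(S,\partial S)\to(N,\partial N)$ is homotopic, as a map of pairs, into $\partial N$ or into $V$.
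\end{enumerate}

\begin{lem}\label{loop}
Let $N$ be as above, with $\pi_1N$ infinite, and suppose that $N$ is not an $I$-bundle over a closed surface. Then there are a finite cover $N'$ and a loop $c'$ in its interior with two properties. The loop $c'$ is nonzero in $H_1(N';\mathbb Q)$, and it has intersection number zero with every map $(S,\partial S)\to(N',\partial N')$ of a sphere, a disc or an annulus.
\end{lem}

\begin{proof}
If $N$ is closed, only spheres occur. They are null-homotopic, and the lemma follows from (a).

Suppose that $N$ is Seifert fibered with boundary. It has a finite cover $N'=F\times S^1$ with $F$ oriented. If $\chi(F)\ge0$, then $N$ is a solid torus or an $I$-bundle over the torus or the Klein bottle, and these are excluded. So $\chi(F)<0$. Let $c'$ be a fiber. Its intersection number with $S$ is the degree of the projection of $S$ to $F$. This degree is zero, as in Corollary \ref{examples}(2).

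In the remaining case $V\ne N$. There is a homotopically nontrivial loop $c$ in the interior of $N\setminus V$: take one parallel to the frontier of $V$, or any nontrivial loop if $V$ is empty. Some power $c^m\neq1$ lies in $G_0$, and hence in $G_i\setminus G_{i+1}$ for some $i$. Let $N'$ be the cover with group $G_i$, and let $c'$ be the closed lift of $c^m$. By (b), it is nonzero in $H_1(N';\mathbb Q)$.

Consider a map $(S,\partial S)\to(N',\partial N')$. Suppose first that it is trivial on $\pi_1S$. Then its boundary curves can be capped in $\partial N'$, and its class vanishes because $\pi_2N'=0$. Otherwise $S$ is an annulus and the map is $\pi_1$-injective. By (c), its projection to $N$ is homotopic as a map of pairs to one that misses $c$. Lifting the homotopy, we see that $S\cdot c'=0$.
\end{proof}

\begin{thm}\label{class}
For a compact, connected, orientable $3$-manifold $X$ with nonempty boundary, the following are equivalent.
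\begin{enumerate}
\item $X$ carries an $\eta_3$-metric.
\item $X$ carries an $\eta$-metric for every $\eta>0$.
\item $X$ is a connected sum of spherical space forms, copies of $S^2\times S^1$, and manifolds obtained by attaching $1$-handles to a disjoint union of balls and $I$-bundles over closed surfaces.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (2) implies (1).

Let us prove that (1) implies (3). Take the prime decomposition of $X$, and cut each summand along compressing discs for as long as possible. Apart from copies of $S^2\times S^1$, the resulting pieces are irreducible, with empty or incompressible boundary. A piece with finite fundamental group is a ball or a spherical space form. So it suffices to exclude a piece $N$ that satisfies the hypotheses of Lemma \ref{loop}.

Suppose there is such a piece, and take $N'$ and $c'$ from the lemma. The manifold $X$ contains a copy $N_0$ of $N$ minus finitely many open balls, and the frontier of $N_0$ in $X$ consists of spheres and discs. The group $\pi_1N$ is a free factor of $\pi_1X$, so there is a retraction $\pi_1X\to\pi_1N$. Let $X'$ be the finite cover that corresponds to the preimage of $\pi_1N'$. It contains a copy $N_0'$ of the part of $N'$ that lies over $N_0$, and we may assume that $c'\subset N_0'$.

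Choose $\alpha\in H^1(N';\mathbb Z)$ with $\alpha(c')\ne0$. The retraction extends $\alpha$ to a class on $X'$. By Theorem \ref{general}, there is a properly embedded sphere, disc or annulus $S\subset X'$ with $S\cdot c'\ne0$.

Make $S$ transverse to the frontier of $N_0'$, so that it meets the frontier in arcs and circles. Cutting $S$ along the arcs produces only spheres, discs and annuli. Cut also along the circles, and keep the pieces that lie in $N_0'$. Cap the circles by singular discs inside the frontier discs or the deleted balls. We obtain maps of spheres, discs and annuli into $(N',\partial N')$ whose total intersection number with $c'$ is $S\cdot c'$. This contradicts Lemma \ref{loop}.

Let us prove that (3) implies (2). Consider an $I$-bundle over a closed surface $F$, and fix a metric $g_F$. On the associated line bundle, the metric $dt^2+e^{-2Ct^2}g_F$ has
$$R=e^{2Ct^2}R_F+8C-24C^2t^2 .$$
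Fix $C$ so large that $R>6$ near $t=0$. For a positive function $y$ on $F$, the boundary of the domain $\{|t|\le\epsilon y\}$ has
$$H=-\tfrac\epsilon2(\Delta y+4Cy)+O(\epsilon^2).$$
Choose $y$ so that $\Delta y+4Cy<0$ at some point, and then take $\epsilon$ small. We get $H\ge-\eta$ everywhere, and $H>0$ on an open subset of each boundary component. For the balls, use small geodesic balls in a round sphere with $R>6$. The closed summands also have metrics with $R>6$.

We join the pieces by two local constructions. First, connected sums can be formed by changing the metric only near the chosen points, with an arbitrarily small loss in the lower bound for $R$ (\cite{GL2}, \cite{BD}). Second, let a domain have $H>0$ near the ends of an exterior arc. Then a thin $1$-handle can be added along the arc, with $H>0$ on the part of the boundary that changes \cite[Theorem 3.1]{LM}.

Each piece with boundary lies in a slightly larger manifold with $R>6$. To attach a $1$-handle, apply the first construction at two points just outside the mean convex parts of the boundary. Then apply the second along an arc through the new neck. Finally, use the first construction for the connected sums. The result has $R>6$ and $H\ge-\eta$.
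\end{proof}

\section{Embedded CMC surfaces in $S^3$}

A closed connected surface in $S^3$ is called unknotted if both of its sides are handlebodies. By Waldhausen's theorem \cite{Wa}, it is then isotopic to the standard surface of the same genus.

\begin{thm}\label{unknot}
Give $S^3$ any metric with $R\ge6$. Every closed connected embedded surface $\Sigma$ with $|H|\le\eta_3$ is unknotted.
\end{thm}

\begin{proof}
Let $X$ be either side of $\Sigma$. It has an $\eta_3$-metric, and it is irreducible because $\Sigma$ is connected. By Theorem \ref{class}, $X$ is obtained by attaching $1$-handles to balls and $I$-bundles.

Suppose that an $I$-bundle occurs. Its zero section $F$ is a closed surface in the interior of $X$, so it is disjoint from $\Sigma$. Since $F$ separates $S^3$, the bundle is $F\times I$, and its two boundary components lie on opposite sides of $F$. Both of them contain points of $\Sigma$. This is impossible, because $\Sigma$ is connected. Hence only balls occur, and $X$ is a handlebody.
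\end{proof}

\begin{cor}
In the unit sphere $S^3$, every closed connected embedded surface of constant mean curvature $H$ with $|H|\le0.43$ is isotopic to the standard surface of its genus.
\end{cor}

Tubes around knots show that Theorem \ref{unknot} requires some bound on $H$. We do not claim that $\eta_3$ is the best constant in this theorem.

\section{Some explicit metrics}

We finish by showing that $\eta_n$ cannot be replaced by a larger number in Theorem \ref{general} or Theorem \ref{class}. The metrics are obtained by replacing the cusps of the model triangle with thin strips.

\begin{thm}\label{sharp}
Let $n\ge3$, and let $F$ be a compact connected oriented surface with boundary and $\chi(F)<0$. Then $F\times T^{n-2}$ carries an $\eta$-metric for every $\eta>\eta_n$. Consequently, for $n\le7$ it carries an $\eta$-metric if and only if $\eta>\eta_n$.
\end{thm}

\begin{proof}
Fix $\delta>0$ and $0<a_1<\eta_n$. Given a small $t_1>0$, choose $t_0\in(0,t_1)$ and a smooth function $p$ on $[0,1]$ such that
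$$0\le p(t)\le t,\qquad p'\le1+\delta,\qquad p(t)=0\ \text{ for }t\le t_0,\qquad p(t)=t\ \text{ for }t\ge t_1 .$$
For $a\in[a_1,\eta_n]$, keep the part of $\beta_a$ where $v\ge t_1$. Continue its two ends symmetrically by the rule
$$v\tan x\cos\sigma=a\,p(v).$$
The new curve is radial where $v\le t_0$. By \eqref{curve} and \eqref{warp}, its product with $T^{n-2}$ has
$$H=-a\,p'(v)\ge-(1+\delta)\eta_n$$
in the metric $g_0+u^2\sum d\theta_i^2$.

Let $\Theta_p(a)$ be half of the angle swept by this curve. It is continuous in $a$. Since $d\tau/dr=\cot\sigma/f$ and $p(v)\le v$, with strict inequality for small $v$, we have $\Theta_p(\eta_n)<\pi/3$. If $t_1$ is small enough, then $\Theta_p(a_1)>\pi/3$, because $\Theta(a_1)>\pi/3$. Fix such a $t_1$ and $p$. For every small $\epsilon>0$ there is then an $a$ with $\Theta_p(a)=\pi/3-\epsilon$.

The corresponding curve and its rotations by $\pm2\pi/3$ bound a region in $P$. Let $r_0$ be the radius at which $v=t_0$. Beyond $r_0$, the region consists of three strips $|\tau-\tau_j|\le\epsilon$.

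Choose $r_0<r_1<r_2<\pi/n$ and cut the strips at $r_2$. Replace $f$ and $u$ by positive smooth functions of $r$ that are unchanged for $r\le r_1$ and constant near $r_2$. Let $\lambda(r)\ge0$ be smooth, equal to $0$ for $r\le r_0$ and to $1$ for $r\ge r_1$. None of these choices depends on $\epsilon$. On the $j$-th strip, multiply $u$ by
$$\exp\big(-C\lambda(r)(\tau-\tau_j)^2\big).$$
By \eqref{warp}, this increases $R$ by $4(n-2)C\lambda/f^2+O(\epsilon)$. Fix $C$, independently of $\epsilon$, so large that this compensates for the change in $f$ and $u$. Then $R\ge n(n-1)-O(\epsilon)$ everywhere. The sides of the strips are geodesics, so $H=O(\epsilon)$ along them.

Near $r=r_2$, the metric and the warping function are independent of $r$ and even in $\tau-\tau_j$. Hence copies of this three-legged region can be glued smoothly along their ends. The surface $F$ is a thickening of a trivalent graph, so it is obtained in this way from $2|\chi(F)|$ copies. We have found a metric on $F\times T^{n-2}$ with $R\ge n(n-1)-O(\epsilon)$ and $H\ge-(1+\delta)\eta_n$. Take $\delta$ and then $\epsilon$ small, and rescale.

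The last statement follows from Corollary \ref{examples}(2).
\end{proof}

\end{document}
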